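\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\cH{\mathcal{H}}
\def\cW{\mathcal{W}}
\def\cT{\mathcal{T}}
\def\cK{\mathcal{K}}
\def\ve{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Wiener cone points and harmonic measure]{Wiener cone points and harmonic measure in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\bR^{d+1}$, $d\ge1$, be any domain and let $\omega$ be its harmonic measure. We prove that $\cH^d\ll\omega$ on a Borel set $E\subset\partial\Omega$ if and only if $\cH^d$-almost every point of $E$ is the vertex of a cone in which the complement of $\Omega$ has a finite Wiener integral. We also characterize the relation $\omega\ll\cH^d$ on sets of $\sigma$-finite measure. No regularity, rectifiability, capacity density or quantitative connectivity is assumed.
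\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem about the harmonic measure $\omega$ of a domain $\Omega\subset\bR^{d+1}$ is to locate the part of $\partial\Omega$ on which it has the same null sets as the Hausdorff measure $\cH^d$. For simply connected planar domains the answer is classical. The theorem of F. and M. Riesz \cite{RR} settles the case of a rectifiable Jordan curve. In general, McMillan \cite{Mc} proved that $\omega$ and $\cH^1$ are mutually absolutely continuous on the set of \emph{cone points}, the vertices of open truncated cones contained in $\Omega$. Pommerenke \cite{Po} proved that the rest of $\omega$ is carried by a set of zero length.

Without simple connectivity, or in higher dimensions, rectifiability of the boundary no longer gives absolute continuity, as examples of Bishop and Jones \cite{BJ}, Wu \cite{Wu} and Ziemer \cite{Z} show. Positive results were obtained by Dahlberg \cite{Da} for Lipschitz domains, by David and Jerison \cite{DJ} for NTA domains with Ahlfors-David regular boundary, and by Badger \cite{Ba} for NTA domains with $\cH^d|_{\partial\Omega}$ locally finite. Mourgoglou \cite{Mo1} then proved, for $d\ge2$, that $\cH^d|_{\partial\Omega}\ll\omega$ if $\Omega$ is uniform, $\partial\Omega$ is rectifiable and lower Ahlfors-David regular, and $\cH^d|_{\partial\Omega}$ is locally finite; see also \cite{ABaHM}. Akman, Bortz, Hofmann and Martell \cite{ABoHM}, and Mourgoglou \cite{Mo2}, replaced uniformity by a measure theoretic condition and weakened the lower regularity. In the converse direction, Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{AHM3TV} showed that rectifiability is necessary in every domain. We refer to \cite{To} for a recent survey.

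The result closest to ours is due to Akman, Azzam and Mourgoglou \cite{AAM}. They assume that $\Omega$ has \emph{big boundary}, that is, $\cH^d_\infty(B(x,r)\setminus\Omega)\ge cr^d$ uniformly for balls centered on (a portion of) $\partial\Omega$. They prove that $\omega$ and $\cH^d$ are then mutually absolutely continuous on the cone points, and that $\omega\ll\cH^d$ on a set of finite measure exactly when $\omega$-almost all of its points are cone points.

All these sufficient conditions produce cones inside $\Omega$, and such cones are not necessary for absolute continuity (see the Appendix). In this paper we give a condition that is necessary and sufficient in every domain. For a ball $B$ of radius $r$, set
\[
\gamma(B)=r^{1-d}\capa(\overline B\setminus\Omega,\,2B),
\]
where $\capa$ is the condenser capacity. For $x\in\partial\Omega$, a unit vector $v$ and $0<\alpha<1$, set
\begin{equation}\label{eq:W}
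W(x,v,\alpha)=\int_0^1\gamma\big(B(x+tv,\alpha t)\big)\,\frac{dt}{t}.
\end{equation}
We call $x$ a \emph{Wiener cone point} if $W(x,v,\alpha)<\infty$ for some $v$ and $\alpha$. Every cone point has this property. When $d\ge2$, it says that the part of $\bR^{d+1}\setminus\Omega$ lying in some cone with vertex $x$ is thin at $x$. We call $x\in\partial\Omega$ \emph{thick} if
\[
\liminf_{r\to0}r^{-d}\,\cH^d_\infty\big(\overline B(x,r)\setminus\Omega\big)>0 .
\]
Let $\cW=\cW(\Omega)$ be the set of Wiener cone points, $\cT$ the set of thick points, and $\cK=\cW\cap\cT$.

\begin{theorem}\label{th:main}
Let $d\ge1$ and let $\Omega\subsetneq\bR^{d+1}$ be a domain.
\begin{enumerate}[(a)]
\item $\cK$ is contained in countably many Lipschitz graphs, and $\cH^d(\cW\setminus\cK)=0$.
\item $\omega|_{\cK}\ll\cH^d|_{\cK}\ll\omega|_{\cK}$.
\item $\omega|_E\perp\cH^d|_E$ for every Borel set $E\subset\partial\Omega\setminus\cK$ of $\sigma$-finite $\cH^d$-measure.
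\item For $\cH^d$-a.e.\ $x\in\cW$ there is a unit vector $\nu$ such that $W(x,\nu,\alpha)<\infty$ for all $\alpha\in(0,1)$.
\end{enumerate}
In particular, for every Borel set $E\subset\partial\Omega$,
\begin{equation}\label{eq:crit1}
\cH^d|_E\ll\omega\quad\Longleftrightarrow\quad\cH^d(E\setminus\cW)=0,
\end{equation}
and, if $E$ has $\sigma$-finite $\cH^d$-measure,
\begin{equation}\label{eq:crit2}
\omega|_E\ll\cH^d\quad\Longleftrightarrow\quad\omega(E\setminus\cK)=0.
\end{equation}
\end{theorem}

Under the hypotheses of \cite{Mo1} or \cite{ABoHM}, almost every boundary point is a cone point (this is shown in \cite{ABoHM}), so the absolute continuity proved there is a case of \eqref{eq:crit1}.

The theorem is sharp in three respects. First, $\cW$ cannot be replaced by the set of cone points, even for uniform domains whose boundary is rectifiable and has locally finite measure; the example is in the Appendix. Second, $\cK$ cannot be replaced by $\cW$ in (b): if $\Omega$ is the complement of a nonpolar compact subset of $\bR^d$ of zero measure, then $\cW=\partial\Omega$. Third, $\sigma$-finiteness cannot be dropped from \eqref{eq:crit2} in general, because Wolff \cite{Wo2} constructed domains in $\bR^3$ whose harmonic measure vanishes on all sets of dimension two. In the plane it can be dropped, and the McMillan--Pommerenke decomposition extends to all domains.

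\begin{corollary}\label{cor:plane}
For every domain $\Omega\subsetneq\bR^2$, the measures $\omega$ and $\cH^1$ are mutually absolutely continuous on $\cK$, and $\omega|_{\partial\Omega\setminus\cK}$ is carried by a set of zero length.
\end{corollary}

Under the capacity density condition, which is weaker than having big boundary, the criterion involves no capacity.

\begin{corollary}\label{cor:cdc}
Suppose that $\gamma(B(y,r))\ge c>0$ for all $y\notin\Omega$ and $0<r<r_0$. Then $\cW$ is the set of cone points. Hence $\cH^d|_E\ll\omega$ if and only if $\cH^d$-almost every point of $E$ is a cone point.
\end{corollary}

Bishop \cite{Bi} used a two-sided planar condition of the type \eqref{eq:W} to decide when two harmonic measures are mutually singular, and when a domain is \emph{Poissonian}, meaning that every bounded harmonic function has the form $z\mapsto\int f\,d\omega^z$ with $f\in L^\infty(\omega)$. Together with \cite{AMTV}, Theorem \ref{th:main} gives such criteria in higher dimensions.

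\begin{corollary}\label{cor:two}
Let $d\ge2$.
\begin{enumerate}[(a)]
\item The harmonic measures of two disjoint domains $\Omega_1,\Omega_2\subset\bR^{d+1}$ are mutually singular if and only if $\cH^d(\cW(\Omega_1)\cap\cW(\Omega_2))=0$.
\item A bounded domain $\Omega\subset\bR^{d+1}$ is Poissonian if and only if the set of $x\in\partial\Omega$ such that $W(x,v,\alpha)+W(x,-v,\alpha)<\infty$ for some $v,\alpha$ has zero $\cH^d$-measure.
\end{enumerate}
\end{corollary}

Several ideas in the proof come from earlier work. The passage to Lipschitz graphs in part (c) rests on \cite{AHM3TV}. Sawtooth sub-domains are used as in \cite{Mc,ABoHM}. The integral \eqref{eq:W} is the nontangential part of the Wiener criterion for minimal thinness of Lelong-Ferrand \cite{LF} and Aikawa \cite{Ai}, and Lemma \ref{lem:decay} proves directly the half of that criterion which we need. The comparison of $\omega$ with the harmonic measures of the two sides of a graph follows the scheme of \cite{Wu,AAM}. To run that scheme with only pointwise thickness we prove Lemma \ref{lem:hall}, a version of Hall's lemma \cite{Ha} for Hausdorff content in Lipschitz domains.

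\section{Background material}

\begin{itemize}
\item The domain $\Omega$ is fixed and $F=\bR^{d+1}\setminus\Omega$. We write $y=(y',y_{d+1})$ and $e=(0,\dots,0,1)$. Balls $B(x,r)$ are open, and $\lambda B(x,r)=B(x,\lambda r)$.
\item The notation $a\lesssim b$ means $a\le Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$. The Hausdorff content is denoted by $\cH^d_\infty$.
\item A Lipschitz graph is a rotation of the graph of a Lipschitz function $\bR^d\to\bR$. A set is rectifiable if countably many Lipschitz graphs cover $\cH^d$-almost all of it.
\item $X_t$ is Brownian motion, with law $\bP^z$ when $X_0=z$. Its exit time from an open set $U$ is $\tau_U$, and $T_K=\inf\{t>0:X_t\in K\}$.
\end{itemize}

The harmonic measure of an open set $U$ is $\omega_U^z(A)=\bP^z(\tau_U<\infty,\ X_{\tau_U}\in A)$. Its null sets depend only on the component containing $z$. We put $\omega=\omega_\Omega^z$ for some $z\in\Omega$. If $V\subset U$, $z\in V$ and $A\cap U=\emptyset$, the strong Markov property gives
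\begin{equation}\label{eq:markov}
\omega_U^z(A)=\omega_V^z(A)+\int_{U\cap\partial V}\omega_U^y(A)\,d\omega_V^z(y).
\end{equation}

For a compact set $K\subset U$, $\capa(K,U)$ is the infimum of $\int|\nabla\varphi|^2$ over $\varphi\in C_c^\infty(U)$ with $\varphi>1$ on $K$. Let $U$ be a ball or the region above a Lipschitz graph, with Green function $G_U$. We use the following facts from \cite{AG,PS}. The equilibrium measure $\lambda_K$ is supported on $K$, has mass $\capa(K,U)$, and satisfies
\begin{equation}\label{eq:equil}
\bP^z(T_K<\tau_U)=G_U\lambda_K(z),\qquad z\in U.
\end{equation}
If $\mu$ is a measure on $K$ with $G_U\mu\le1$ on $K$, then $\mu(K)\le\capa(K,U)$ and, by the domination principle,
\begin{equation}\label{eq:dom}
G_U\mu(z)\le\bP^z(T_K<\tau_U),\qquad z\in U.
\end{equation}

\begin{lemma}\label{lem:cap}
Let $B$ be a ball of radius $r$. Then $\gamma(B)\lesssim1$, and the following hold.
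\begin{enumerate}[(i)]
\item If $\overline B\subset\bigcup_{i=1}^n\overline{B_i}$, where the $B_i$ have radii $\sim r$, then $\gamma(B)\lesssim\sum_i\gamma(B_i)$.
\item $\bP^z(T_{F\cap\overline B}<\tau_{2B})\gtrsim\gamma(B)$ for $z\in\overline B$.
\item If $\mu(\overline B(y,s))\le s^d$ for all $y,s$, then $\mu(F\cap\overline B)\lesssim r^d\gamma(B)$. In particular $\cH^d_\infty(F\cap\overline B)\lesssim r^d\gamma(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound follows by scaling. For (i), use subadditivity and the estimate $\capa(K,2B)\sim\capa(K,2B_i)$ for $K\subset\overline B\cap\overline{B_i}$, which follows by multiplying test functions by a cutoff and applying Poincar\'e's inequality. Part (ii) follows from \eqref{eq:equil}, since $G_{2B}\gtrsim r^{1-d}$ on $\overline B\times\overline B$. For (iii), summation over dyadic annuli gives $G_{2B}(\mu|_{F\cap\overline B})\lesssim r$, also when $d=1$. The last assertion is then a consequence of Frostman's lemma.
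\end{proof}

Both $\gamma(B(y,r))$ and $\cH^d_\infty(F\cap\overline B(y,r))$ are upper semicontinuous in $(y,r)$. Thus $W(\cdot,v,\alpha)$ is a Borel function, and $\cT$ is the union of the closed sets
\[
\cT_j=\{x\in\partial\Omega:\ \cH^d_\infty(F\cap\overline B(x,r))\ge r^d/j\ \text{ for }0<r\le1\}.
\]
By Lemma \ref{lem:cap}(i), $W(x,v',\alpha')\lesssim W(x,v,\alpha)$ whenever $B(v',\alpha')\subset B(v,\alpha)$. So countably many pairs $(v,\alpha)$ suffice to define $\cW$, and $\cW$ is Borel. On subsets of a Lipschitz graph $\Gamma$ we have $\cH^d_\infty\sim\cH^d$, so Lebesgue's density theorem gives
\begin{equation}\label{eq:thick}
\cH^d\big((\Gamma\cap\partial\Omega)\setminus\cT\big)=0 .
\end{equation}

We need two facts from geometric measure theory; see \cite[Chapters 6, 8 and 15]{Ma}.

\begin{theorem}\label{th:gmt}
\begin{enumerate}[(i)]
\item Every Borel set of positive $\cH^d$-measure contains a compact set $E$ such that $\cH^d(E)>0$ and $\cH^d(E\cap B(y,r))\le Cr^d$ for some $C$ and all $y,r$.
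\item Let $E$ be a Borel set with $\cH^d(E)<\infty$, and let $Y$ be an open two-sided circular cone with vertex $0$. If $\cH^d(E\cap(x+Y)\cap B(x,r))=o(r^d)$ as $r\to0$ for $\cH^d$-a.e.\ $x\in E$, then $E$ is rectifiable.
\end{enumerate}
\end{theorem}

Finally, we recall the rectifiability theorem mentioned in the introduction.

\begin{theorem}[{\cite[Theorem 1.1(b)]{AHM3TV}}]\label{th:7}
Let $d\ge1$ and let $\Omega\subsetneq\bR^{d+1}$ be a domain. If $E\subset\partial\Omega$, $\cH^d(E)<\infty$ and $\cH^d|_E\ll\omega$, then $E$ is rectifiable.
\end{theorem}

\section{Graph domains and interior sub-domains}

A \emph{graph domain} is a set $D=\{y:y_{d+1}>\phi(y')\}$, where $\phi$ is $L$-Lipschitz on $\bR^d$. We write $\Gamma=\partial D$, $\delta(y)=\dist(y,\Gamma)$ and $\Delta(x,r)=\Gamma\cap B(x,r)$. Note that $\delta(x+te)\ge t(1+L^2)^{-1/2}$ for $x\in\Gamma$. Implicit constants may depend on $d$ and $L$. The next lemma collects standard estimates; see \cite{Da,JK}.

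\begin{lemma}\label{lem:std}
\begin{enumerate}[(i)]
\item $\omega_D^p$ and $\cH^d|_\Gamma$ are mutually absolutely continuous. Given $\Lambda,\ve>0$, there is $\eta=\eta(d,L,\Lambda,\ve)>0$ with the following property. If $x\in\Gamma$, $p\in D\cap B(x,\Lambda r)$, $\delta(p)\ge r/\Lambda$, $S\subset\Delta(x,r)$ and $\omega_D^p(S)\le\eta$, then $\cH^d(S)\le\ve r^d$.
\item There is $M=M(d,L)\ge4$ such that $G_D(p,x+re)\sim r^{1-d}\omega_D^p(\Delta(x,r))$ if $x\in\Gamma$ and $|p-x|\ge Mr$.
\item There is $\beta=\beta(d,L)\in(0,1)$ such that $G_D(z,y)\lesssim\delta(z)^\beta|z-y|^{1-d-\beta}$ for all $y,z\in D$.
\item Let $y\in D$, and let $u\ge0$ and $h>0$ be harmonic in $D\cap B(y,s)$ and vanish continuously on $\Gamma\cap B(y,s)$. Then $u(y)/h(y)\sim u(y^*)/h(y^*)$, where $y^*=y+\frac s2e$.
\item If $y,z\in D$, $|y-z|\le\Lambda r$ and $\delta(y),\delta(z)\ge r/\Lambda$, then $y$ and $z$ are joined by a curve of length $\lesssim_\Lambda r$ on which $\delta\gtrsim_\Lambda r$.
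\end{enumerate}
\end{lemma}

In (iii), the factor $(\delta(z)/|z-y|)^\beta$ expresses H\"older decay at the boundary, and for $d=1$ it also absorbs the logarithmic pole. Part (iv) follows from Harnack's inequality along $[y,y^*]$ if $\delta(y)\gtrsim s$. Otherwise one first applies the boundary Harnack principle at the point of $\Gamma$ below $y$.

We next build a sub-domain over a nonempty compact set $A\subset\Gamma$ and cover it by balls. Fix $0<\alpha\le\frac18(1+L^2)^{-1/2}$ and $0<t_0\le1$. Put $\sigma=\alpha/100$ and $t_k=(1+\sigma)^{-k}t_0$. For $k\ge1$, let $\{x_{k,i}\}_i$ be a maximal $\sigma t_k$-separated subset of $A$, and define
\[
B_{k,i}=B\big(x_{k,i}+t_ke,\tfrac12\alpha t_k\big),\qquad
D_A=\bigcup_{x\in A}\{y:|y'-x'|<\sigma(y_{d+1}-x_{d+1})\}.
\]

\begin{lemma}\label{lem:saw}
\begin{enumerate}[(i)]
\item $D_A$ is a graph domain, $D_A\subset D$, $A\subset\partial D_A$, and $4B_{k,i}\subset D$.
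\item Every $y\in D_A$ with $\delta(y)\le\alpha t_1$ belongs to some $B_{k,i}$.
\item $B_{k,i}\subset B(x+te,\alpha t)$ whenever $|x-x_{k,i}|<\sigma t_k/2$ and $t_k\le t\le t_{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $D_A$ lies above the graph of $\min_{x\in A}(x_{d+1}+|y'-x'|/\sigma)$. Since $1/\sigma>L$, this function is at least $\phi$, with equality on the projection of $A$. Also $\delta(x+te)\ge8\alpha t$ for $x\in\Gamma$. This gives (i).

For (ii), write $y=x+te+w$ with $x\in A$ and $|w|<\sigma t$. Then $\delta(y)\ge\alpha t$, so $t_{k+1}<t\le t_k$ for some $k\ge1$. Choose $i$ with $|x-x_{k,i}|\le\sigma t_k$. The distance from $y$ to the center of $B_{k,i}$ is at most $3\sigma t_k<\alpha t_k/2$.

In (iii) the two centers are within $2\sigma t_k<\alpha t_k/2$ of each other.
\end{proof}

\section{Main lemmas}

We begin with the geometry of $\cW$.

\begin{lemma}\label{lem:structure}
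Fix $v$ and $\alpha$, and let $S=\{x\in\partial\Omega:W(x,v,\alpha)<\infty\}$. Then $S\cap\cT$ is contained in countably many Lipschitz graphs over $v^\perp$, and $\cH^d(S\setminus\cT)=0$.
\end{lemma}

\begin{proof}
Constants may depend on $\alpha$. If $0<t\le1/2$ and $|y-x-tv|\le\alpha t/4$, then
\begin{equation}\label{eq:incl}
\overline B(y,\alpha t/4)\subset B(x+sv,\alpha s)\qquad\text{for }t\le s\le(1+\alpha/4)t .
\end{equation}
If moreover $y\in\cT_j$, Lemma \ref{lem:cap}(iii) gives $\int_t^{2t}\gamma(B(x+sv,\alpha s))\frac{ds}s\ge c/j$. Now $S\cap\cT$ is covered by the sets
\[
S_{j,n}=\Big\{x\in\cT_j:\int_0^{2/n}\gamma(B(x+sv,\alpha s))\,\frac{ds}s<\frac cj\Big\},\qquad j\ge1,\ n\ge2.
\]
If $x,y\in S_{j,n}$ and $0<|x-y|\le1/n$, the preceding bound, applied in both orders, shows that $(y-x)/|y-x|$ is at distance more than $\alpha/4$ from $\pm v$. So every subset of $S_{j,n}$ of diameter at most $1/n$ lies in a Lipschitz graph over $v^\perp$.

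Suppose that $\cH^d(S\setminus\cT)>0$. By Theorem \ref{th:gmt}(i) there is a compact set $E\subset S\setminus\cT$ on which $W(\cdot,v,\alpha)$ is bounded, and such that $\mu=\cH^d|_E$ is nonzero and satisfies $\mu(B(y,r))\lesssim r^d$. Let $Y^+=\{y:|y-|y|v|<\alpha|y|/4\}$. By \eqref{eq:incl} with $t=|y-x|$, Fubini's theorem and Lemma \ref{lem:cap}(iii),
\[
\int_{(x+Y^+)\cap B(x,1/2)}\frac{d\mu(y)}{|x-y|^d}
\lesssim\int_0^1\frac{\mu(B(x+sv,\alpha s))}{s^d}\,\frac{ds}s\lesssim W(x,v,\alpha)\lesssim1
\]
for $x\in E$. Integrate this against $d\mu(x)$ and exchange the roles of $x$ and $y$. It follows that the integral on the left, with $-Y^+$ in place of $Y^+$, is also finite for $\mu$-a.e.\ $x$. Hence, with $Y=Y^+\cup(-Y^+)$,
\[
\frac{\mu((x+Y)\cap B(x,r))}{r^d}\le\int_{(x+Y)\cap B(x,r)}\frac{d\mu(y)}{|x-y|^d}\longrightarrow0\qquad(r\to0)
\]
for $\mu$-a.e.\ $x$. By Theorem \ref{th:gmt}(ii), $E$ is rectifiable. Then \eqref{eq:thick} gives $\cH^d(E)=\cH^d(E\setminus\cT)=0$, a contradiction.
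\end{proof}

In the rest of this section $D$ is a graph domain. The next lemma says that Brownian motion in $D$ is likely to hit any set of large content, however that set is spread among the scales.

\begin{lemma}\label{lem:hall}
Let $x\in\Gamma$, and let $K\subset\overline D\cap\overline B(x,r)$ be compact with $\cH^d_\infty(K)\ge\kappa r^d$, $\kappa>0$. If $z\in D\cap B(x,\Lambda r)$ and $\delta(z)\ge r/\Lambda$, then
\[
\bP^z(T_K\le\tau_D)\ge c(d,L,\kappa,\Lambda)>0 .
\]
\end{lemma}

\begin{proof}
Assume $x=0$ and $r=1$. Let $R=L+3$, $p=(M+2)Re$ and $g=G_D(p,\cdot)$. The function $w(z)=\bP^z(T_K\le\tau_D)$ is harmonic in $B(p,2)\subset D\setminus K$, so $w\sim w(p)$ on $\overline B(p,1)$. By Lemma \ref{lem:std}(v), Brownian motion from $z$ reaches this ball before leaving $D$ with probability $\gtrsim1$. It therefore suffices to show $w(p)\gtrsim1$.

Frostman's lemma gives a measure $\mu$ on $K$ with $\mu(\overline B(y,s))\le s^d$ for all $y,s$ and with mass $a\gtrsim1$. If $\mu(K\cap\Gamma)\ge a/2$, then $\cH^d(K\cap\Gamma)\gtrsim1$, and $w(p)\ge\omega_D^p(K\cap\Gamma)\gtrsim1$ by Lemma \ref{lem:std}(i). So assume that there is a compact set $K_1\subset K\cap D$ with $\mu(K_1)\ge a/2$.

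For $y\in K_1$ let $\hat y=(y',\phi(y'))$ and $\ell(y)=|y-\hat y|$. Both $|\hat y|$ and $\ell(y)$ are at most $L+1$. For $\ve>0$ consider the compact set
\[
K_2=\{y\in K_1:\ g(\hat y+se)\ge\ve s\ \text{ for all }s\in[\ell(y),R]\}.
\]

\textbf{Claim:} $\mu(K_2)\ge a/4$ for some $\ve=\ve(d,L,\kappa)>0$.

Each $y\in K_1\setminus K_2$ lies in a ball $\overline B(\hat y,s)$ with $s\le R$ and $g(\hat y+se)<\ve s$. By Lemma \ref{lem:std}(ii), $\omega_D^p(\Delta(\hat y,s))\lesssim\ve s^d$. Choose disjoint balls $\overline B(\hat y_i,s_i)$ from this family whose fivefold dilates cover $K_1\setminus K_2$, and let $S=\bigcup_i\Delta(\hat y_i,s_i)\subset\Delta(0,2R)$. Then
\[
\mu(K_1\setminus K_2)\lesssim\sum_is_i^d\sim\cH^d(S),\qquad
\omega_D^p(S)\lesssim\ve\sum_is_i^d\lesssim\ve .
\]
By Lemma \ref{lem:std}(i), $\cH^d(S)$ is as small as we wish when $\ve$ is small. The claim follows, and we fix this $\ve$.

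Define
\[
\Phi(z)=\int_{K_2}\frac{G_D(z,y)}{g(y)}\,d\mu(y),
\]
so that $\Phi(p)=\mu(K_2)\gtrsim1$. Let $y,z\in K_2$ be distinct, and put $s=|y-z|\le2$ and $y^*=y+\frac s2e$. Since $y\in K_2$ and $\delta(z)\le\ell(y)+s$,
\[
g(y^*)\ge\ve\big(\ell(y)+s/2\big)\gtrsim\max(\delta(z),s).
\]
Neither $z$ nor $p$ lies in $B(y,s)$, and $|z-y^*|\ge s/2$. So Lemma \ref{lem:std}(iv) and (iii) give
\[
\frac{G_D(z,y)}{g(y)}\lesssim\frac{G_D(z,y^*)}{g(y^*)}\lesssim\frac{\delta(z)^\beta s^{1-d-\beta}}{\max(\delta(z),s)} .
\]
Summing over the annuli $|y-z|\sim2^j\delta(z)$, we obtain
\[
\Phi(z)\lesssim\sum_{j\in\bZ}\frac{2^{j(1-\beta)}}{\max(1,2^j)}\lesssim1,\qquad z\in K_2 .
\]
By \eqref{eq:dom}, $1\lesssim\Phi(p)\lesssim\bP^p(T_{K_2}<\tau_D)\le w(p)$.
\end{proof}

The last lemma shows what happens when the Wiener integral diverges.

\begin{lemma}\label{lem:decay}
Let $x\in\Gamma\cap\partial\Omega$, let $v$ be a unit vector and let $0<\alpha\le1/8$. Suppose that $B(x+tv,2\alpha t)\subset D$ for all small $t$ and that $W(x,v,\alpha)=\infty$. Then, for every $p\in V:=\Omega\cap D$,
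\begin{equation}\label{eq:decay}
\lim_{r\to0}\frac{\omega_V^p(\Delta(x,r))}{\omega_D^p(\Delta(x,r))}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Constants may depend on $\alpha$. Let $B_t=B(x+tv,\alpha t)$, and fix $t_0\le\min(1,|p-x|/4)$ so that $2B_t\subset D$ for $t\le t_0$. For $z\in S_t:=D\cap\partial B(x,4t)$ put $z^*=z+te$. By Lemma \ref{lem:std}(v) there is $\theta\in(0,1/2)$, depending only on $d,L,\alpha$, such that $z^*$ is joined to the center of $B_t$ by a curve of length $\lesssim t$ on which $\delta\ge2\theta t$. Set
\[
U=D\setminus\overline B(x,\theta t),\qquad K=F\cap\overline{B_t},\qquad q(y)=\bP^y(T_K<\tau_U).
\]
The curve stays at distance at least $\theta t$ from $\partial U$, and $2B_t\subset U$. So Lemma \ref{lem:cap}(ii) and the strong Markov property give $q(z^*)\gtrsim\gamma(B_t)$.

Let $r<\theta t$. Put $h(y)=\omega_D^y(\Delta(x,r))$ and $u(y)=\omega_V^y(\Delta(x,r))$, with $u=0$ on $D\setminus V$. For $z\in S_t$, both $q$ and $h$ are harmonic in $D\cap B(z,2t)$ and vanish on $\Gamma\cap B(z,2t)$. By Lemma \ref{lem:std}(iv) and Harnack's inequality for $h$,
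\begin{equation}\label{eq:q}
\frac{q(z)}{h(z)}\sim\frac{q(z^*)}{h(z^*)}\gtrsim\frac{\gamma(B_t)}{\min_{\overline{B_t}}h}.
\end{equation}

Define $m(\rho)=\sup\{u(y)/h(y):y\in D,\ |y-x|\ge\rho\}\le1$. Write $\tau=\tau_U$, and let $\mathcal A$ be the event $\{\tau<T_K,\ X_\tau\in D\}$. A path from $z\in S_t$ can leave $V$ through $\Delta(x,r)$ only if $\mathcal A$ occurs. The strong Markov property therefore gives
\begin{align*}
u(z)&\le\bE^z[u(X_\tau);\mathcal A]\le m(\theta t)\,\bE^z[h(X_\tau);\mathcal A],\\
h(z)&=\bE^z[h(X_\tau);\mathcal A]+\bE^z[h(X_{T_K});T_K<\tau].
\end{align*}
The last term is at least $q(z)\min_{\overline{B_t}}h$, hence at least $c\gamma(B_t)h(z)$ by \eqref{eq:q}. Thus $u\le e^{-c\gamma(B_t)}m(\theta t)\,h$ on $S_t$. Stopping on $S_t$ extends this inequality to $D\setminus B(x,4t)$, that is,
\[
m(4t)\le e^{-c\gamma(B_t)}\,m(\theta t)\qquad\text{whenever }r<\theta t,\ t\le t_0 .
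\]
Iterate with ratio $\lambda=\theta/4$ and let $r\to0$. For every $t\le t_0$ we get
\[
\limsup_{r\to0}\frac{u(p)}{h(p)}\le\exp\Big(-c\sum_{k\ge0}\gamma(B_{\lambda^kt})\Big).
\]
The integral of the sum over $t\in[\lambda t_0,t_0]$ against $dt/t$ equals $\int_0^{t_0}\gamma(B_t)\frac{dt}t=\infty$. So the sum is not bounded in $t$, and \eqref{eq:decay} follows.
\end{proof}

\section{Core of the proof of Theorem \ref{th:main}}

We first show that convergence of the Wiener integral is sufficient.

\begin{proposition}\label{prop:suff}
Let $D$ be a graph domain, and let $E\subset\Gamma\cap\partial\Omega$ be a Borel set with $\cH^d(E)>0$. Suppose that, for some $\alpha$, $W(x,e,\alpha)<\infty$ for all $x\in E$. Then $\omega^z_{\Omega\cap D}(E)>0$ for some $z\in\Omega\cap D$. In particular $\omega(E)>0$.
\end{proposition}

\begin{proof}
Decreasing $\alpha$ and shrinking $E$, we may assume that $\alpha\le\frac18(1+L^2)^{-1/2}$, that $E$ is compact, and that $W(\cdot,e,\alpha)$ is bounded on $E$. Let $\sigma=\alpha/100$. Choose $p$ so high above $E$ that $\dist(p,E)\ge M$ and $|p'-x'|<\sigma(p_{d+1}-x_{d+1})$ for all $x\in E$. By Lebesgue differentiation on $\Gamma$, there are a compact set $A\subset E$ with $\cH^d(A)>0$, and constants $t_0\in(0,1]$ and $N$, such that
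\begin{equation}\label{eq:dens}
\cH^d(E\cap B(x,r))\ge r^d/N,\qquad\omega_D^p(\Delta(x,r))\le Nr^d\qquad(x\in A,\ r\le t_0).
\end{equation}
Take $D_A$ and $B_{k,i}$ as in Lemma \ref{lem:saw}, and let $K_{k,i}=F\cap\overline{B_{k,i}}$. Note that $p\in D_A$. Constants may now depend on $\alpha$ and $N$.

By Harnack's inequality, Lemma \ref{lem:std}(ii) and \eqref{eq:dens}, $G_D(p,\cdot)\lesssim t_k$ on $\overline{B_{k,i}}$. Also $\capa(K_{k,i},D)\le\capa(K_{k,i},2B_{k,i})$. So \eqref{eq:equil} gives the first inequality below, while the second follows from \eqref{eq:dens}, Lemma \ref{lem:saw}(iii) and Lemma \ref{lem:cap}(i):
\begin{align*}
\bP^p(T_{K_{k,i}}<\tau_D)&\lesssim t_k^d\,\gamma(B_{k,i})\\
&\lesssim\int_{E\cap B(x_{k,i},\sigma t_k/2)}\int_{t_k}^{t_{k-1}}\gamma(B(x+te,\alpha t))\,\frac{dt}t\,d\cH^d(x).
\end{align*}
For each $k$ the balls $B(x_{k,i},\sigma t_k/2)$ are disjoint. Hence
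\[
\sum_{k,i}\bP^p(T_{K_{k,i}}<\tau_D)\lesssim\int_EW(x,e,\alpha)\,d\cH^d(x)<\infty .
\]
By the Borel--Cantelli lemma, almost every path from $p$ meets only finitely many of the sets $K_{k,i}$ before time $\tau_D$.

By Lemma \ref{lem:std}(i) applied to $D_A$, with positive probability the path leaves $D_A$ at a point of $A$. On this event $\tau:=\tau_{D_A}=\tau_D$. The finitely many sets $K_{k,i}$ that were visited form a compact subset of $D$, so the path avoids them at all times $t<\tau$ close enough to $\tau$. At such times it lies in $\bigcup B_{k,i}$, by Lemma \ref{lem:saw}(ii), and therefore it lies in $\Omega$.

Consequently, for some rational $s$, the following event has positive probability: $s<\tau$, $X_t\in\Omega\cap D$ for $s\le t<\tau$, and $X_\tau\in A$. The Markov property at time $s$ gives $\omega^z_{\Omega\cap D}(A)>0$ for some $z$. By \eqref{eq:markov}, $\omega(E)>0$.
\end{proof}

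For the converse, let $\Gamma$ be a Lipschitz graph, rotated so that $e$ is its vertical direction. Let $D^+$ and $D^-$ be the regions above and below it, and put $V^\pm=\Omega\cap D^\pm$. The results of the previous sections apply to $D^-$ by reflection.

\begin{proposition}\label{prop:side}
Let $E\subset\Gamma\cap\cT$ be a Borel set with $\omega^z_{V^\pm}(E)=0$ for both signs and all $z\in V^\pm$. Then $\omega(E)=0$.
\end{proposition}

\begin{proof}
We may assume that $E$ is a nonempty compact subset of some $\cT_j$. Let $U=\Omega\cap B(0,R)$, where $E\subset B(0,R)$, and let $u(z)=\omega_U^z(E)$, with $u=0$ off $U$. As $R\to\infty$, $u(z)$ increases to $\omega^z_\Omega(E)$, so it suffices to show $u\equiv0$. There is $\kappa>0$ such that
\[
\cH^d_\infty(F\cap\overline B(x,r))\ge2\kappa r^d\qquad(x\in E,\ 0<r\le2R).
\]
Let $m=\sup_\Gamma u$. Since $\omega^z_{U\cap D^\pm}(E)\le\omega^z_{V^\pm}(E)=0$, formula \eqref{eq:markov} gives
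\begin{equation}\label{eq:side}
u(z)\le m\,\omega^z_{U\cap D^\pm}(U\cap\Gamma),\qquad z\in U\cap D^\pm .
\end{equation}
In particular $u\le m$ everywhere.

Fix $y\in U\cap\Gamma$, and choose $x\in E$ with $|x-y|=\dist(y,E)=:r\in(0,2R]$. One of the two sets $F\cap\overline B(x,r)\cap\overline{D^\pm}$ has content at least $\kappa r^d$. Call it $K$, and assume that the sign is $+$. Let
\[
B=B\big(y+\tfrac r2e,\ \tfrac r8(1+L^2)^{-1/2}\big).
\]
Then $\overline B\subset D^+\cap B(y,3r/4)$ and $\dist(B,\Gamma)\gtrsim r$. A path that meets $K$ by time $\tau_{D^+}$ leaves $U\cap D^+$ at a point outside $U$. So Lemma \ref{lem:hall} and \eqref{eq:side} give $u\le(1-c_1)m$ on $\overline B$, where $c_1=c_1(d,L,\kappa)>0$.

Let $T$ be the exit time from $B(y,3r/4)\setminus\overline B$. Then $\bP^y(X_T\in\overline B)\ge c_2(d,L)>0$. Since $\overline B(y,3r/4)$ does not meet $E$,
\[
u(y)=\bE^y[u(X_T);T<\tau_U]\le\bE^y[u(X_T)]\le(1-c_1c_2)\,m .
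\]
Taking the supremum over $y$ gives $m=0$.
\end{proof}

\begin{proposition}\label{prop:graph}
For every Lipschitz graph $\Gamma$ we have $\omega|_{\Gamma\cap\cT}\ll\cH^d$. Moreover, for $\omega$-a.e.\ $x\in\Gamma\cap\cT$ there is a unit normal $\nu$ to $\Gamma$ at $x$ such that $W(x,\nu,\alpha)<\infty$ for all $\alpha\in(0,1)$.
\end{proposition}

\begin{proof}
On subsets of $\Gamma$ we have $\omega^z_{V^\pm}\le\omega^z_{D^\pm}\ll\cH^d$. So the first assertion follows from Proposition \ref{prop:side}.

Choose one point in each component of $V^\pm$. Let $Z^\pm$ be the Borel set of $x\in\Gamma$ at which \eqref{eq:decay} holds for $D^\pm$ and $V^\pm$, for each of the chosen points $p$. By the Besicovitch differentiation theorem, the density of $\omega^p_{V^\pm}|_\Gamma$ with respect to $\omega^p_{D^\pm}$ vanishes almost everywhere on $Z^\pm$. Hence $\omega^z_{V^\pm}(Z^\pm)=0$ for all $z\in V^\pm$, and Proposition \ref{prop:side} gives $\omega(\cT\cap Z^+\cap Z^-)=0$.

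By this and Rademacher's theorem, at $\omega$-a.e.\ $x\in\Gamma\cap\cT$ the graph has a tangent plane and $x$ lies outside one of the sets $Z^\pm$. Say $x\notin Z^+$, and let $\nu$ be the upward unit normal at $x$. If $|v|=1$, $0<\alpha'\le1/8$ and $v\cdot\nu>2\alpha'$, then $B(x+tv,2\alpha't)\subset D^+$ for small $t$. So $W(x,v,\alpha')<\infty$ by Lemma \ref{lem:decay}. For any $\alpha<1$, the set $\overline B(\nu,\alpha)$ is compact in $\{y\cdot\nu>0\}$, and so it is covered by finitely many balls $B(\rho v,\rho\alpha')$ with $\rho>0$ and $(v,\alpha')$ as above. Lemma \ref{lem:cap}(i) now gives $W(x,\nu,\alpha)<\infty$.
\end{proof}

\section{End of the proof of Theorem \ref{th:main}}

Part (a) is Lemma \ref{lem:structure}, applied to countably many pairs $(v,\alpha)$.

By (a) and Proposition \ref{prop:graph}, $\omega|_\cK\ll\cH^d$. Conversely, let $E\subset\cK$ be Borel with $\cH^d(E)>0$. By Lemma \ref{lem:structure} there are $v$, $\alpha$ and a Lipschitz graph over $v^\perp$ containing a subset of $E$ of positive measure on which $W(\cdot,v,\alpha)<\infty$. After a rotation, Proposition \ref{prop:suff} gives $\omega(E)>0$. This proves (b). Part (d) follows from (a), (b) and Proposition \ref{prop:graph}.

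Suppose that (c) fails for a set $E$. By the Lebesgue decomposition theorem there is a Borel set $E'\subset E$ with $0<\cH^d(E')<\infty$ and $\cH^d|_{E'}\ll\omega$. By Theorem \ref{th:7} and \eqref{eq:thick}, there is a Lipschitz graph $\Gamma$ such that $E''=E'\cap\Gamma\cap\cT$ has positive $\cH^d$-measure. Then $\omega(E'')>0$. But $E''\subset\cT\setminus\cK$ contains no Wiener cone point, so $\omega(E'')=0$ by Proposition \ref{prop:graph}. This contradiction proves (c).

If $\cH^d(E\setminus\cW)=0$, then $\cH^d|_E\ll\omega$ by (a) and (b). Otherwise, Theorem \ref{th:gmt}(i) gives a compact subset of $E\setminus\cW$ of positive finite measure. By (c), $\cH^d$-almost all of this subset lies in an $\omega$-null set, so $\cH^d|_E\not\ll\omega$. This proves \eqref{eq:crit1}. Finally, \eqref{eq:crit2} is immediate from (b) and (c). \qed

\begin{proof}[Proof of Corollary \ref{cor:plane}]
Wolff \cite[Theorem 1 and Remark (1)]{Wo1} proved that the harmonic measure of any planar domain is carried by a set $\Sigma$ of $\sigma$-finite length. Apply Theorem \ref{th:main}(b), and (c) with $E=\Sigma\setminus\cK$.
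\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cdc}]
Suppose $W(x,v,\alpha)<\infty$. If $t$ is small and $B(x+tv,\alpha t/4)$ contains a point of $F$, then \eqref{eq:incl} and Lemma \ref{lem:cap}(i) give $\int_t^{2t}\gamma(B(x+sv,\alpha s))\frac{ds}s\gtrsim1$. This cannot happen for arbitrarily small $t$, so $x$ is a cone point. Now use \eqref{eq:crit1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
(a) Let $\omega_i$ be the harmonic measure of $\Omega_i$ and $S=\cW(\Omega_1)\cap\cW(\Omega_2)$. By \eqref{eq:crit1}, $\cH^d|_S\ll\omega_i$ for $i=1,2$. So $\omega_1\not\perp\omega_2$ if $\cH^d(S)>0$.

Conversely, if $\omega_1\not\perp\omega_2$, they are mutually absolutely continuous on a set $E\subset\partial\Omega_1\cap\partial\Omega_2$ of positive harmonic measure. By \cite[Theorem 1.1]{AMTV}, such a set contains a rectifiable set $E'$ with $\omega_1(E\setminus E')=0$ on which $\omega_1$, $\omega_2$ and $\cH^d$ are mutually absolutely continuous. Then $\cH^d(E')>0$, and $\cH^d(E'\setminus S)=0$ by \eqref{eq:crit1}.

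(b) Bishop \cite[Theorem 1.1]{Bi} proved, in all dimensions, that $\Omega$ is Poissonian if and only if $\omega_1\perp\omega_2$ for all disjoint sub-domains $\Omega_1,\Omega_2$ of $\Omega$ with $\partial\Omega_1\cap\partial\Omega_2\subset\partial\Omega$. Let $S'$ be the set in the statement.

Suppose that such a pair has $\omega_1\not\perp\omega_2$, so that $\cH^d(S)>0$ by (a). At almost every $x\in S$, Theorem \ref{th:main}(d) gives vectors $\nu_1,\nu_2$ for $\Omega_1,\Omega_2$. If $\nu_1\ne-\nu_2$, the half-spaces $\{y\cdot\nu_i>0\}$ intersect. By Lemma \ref{lem:cap}(i), some pair $(v,\alpha)$ then gives a finite Wiener integral at $x$ for both domains. This is impossible: the complements of $\Omega_1$ and $\Omega_2$ cover every ball $B$, so $\gamma_{\Omega_1}(B)+\gamma_{\Omega_2}(B)\gtrsim1$. Hence $\nu_1=-\nu_2$. Since $\Omega_i\subset\Omega$, we get $x\in S'$, and so $\cH^d(S')>0$.

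Conversely, let $\cH^d(S')>0$. By Lemma \ref{lem:structure}, after a rotation there is a compact set $E$ of positive measure in the graph of a Lipschitz function $\phi$, with $W(\cdot,\pm e,\alpha)<\infty$ on $E$ for some $\alpha$. Let $\psi$ be the distance in $\bR^d$ to the projection of $E$. Let $D^+$ be the region above the graph of $\phi+\psi$, and $D^-$ the region below the graph of $\phi-\psi$. Their closures meet exactly in $E$. By Proposition \ref{prop:suff}, every Borel subset of $E$ of positive measure has positive harmonic measure in some component of $\Omega\cap D^+$, and likewise for $D^-$. By the Lebesgue decomposition theorem, there are a component $\Omega_1$ of $\Omega\cap D^+$ and a set $E_1\subset E$ with $0\ne\cH^d|_{E_1}\ll\omega_1$. In the same way there are a component $\Omega_2$ of $\Omega\cap D^-$ and $E_2\subset E_1$ with $0\ne\cH^d|_{E_2}\ll\omega_2$. Thus $\omega_1\not\perp\omega_2$, while $\partial\Omega_1\cap\partial\Omega_2\subset E\subset\partial\Omega$.
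\end{proof}

\appendix
\section{}

We give the example announced in the introduction. It is a champagne region, of the kind studied in \cite{GG}. Let $d\ge2$ and $0<\ve_k\le1/10$, and set
\[
\Omega=\bR^{d+1}_+\setminus\bigcup_{k\ge1}\bigcup_{j\in\bZ^d}\overline B\big(2^{-k}(j,1),\,\ve_k2^{-k}\big).
\]
The threefold dilates of these balls are disjoint and lie in $\bR^{d+1}_+$. Diverting good curves of the half-space around the balls therefore shows that $\Omega$ is uniform. Its boundary consists of $\bR^d$ and countably many spheres, so it is rectifiable. The measure $\cH^d|_{\partial\Omega}$ is locally finite exactly when $\sum\ve_k^d<\infty$. Every boundary point is thick, and every point of the spheres is a cone point.

For almost every $x\in\bR^d$ the sequence $2^kx$ is dense modulo $\bZ^d$. Every open cone in $\bR^{d+1}_+$ with vertex at such an $x$ contains centers of removed balls arbitrarily close to $x$. Thus almost no point of $\bR^d$ is a cone point, whatever the $\ve_k$ are.

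Suppose that $\sum\ve_k^{d-1}<\infty$. For $x\in\bR^d$, the ball $\overline B(x+te,t/2)$ meets a bounded number of removed balls, all with $2^{-k}\sim t$. Hence $W(x,e,1/2)\lesssim\sum\ve_k^{d-1}$. So $\cK=\partial\Omega$, and $\omega$ and $\cH^d|_{\partial\Omega}$ are mutually absolutely continuous.

Suppose instead that $\sum\ve_k^{d-1}=\infty$. There are $s_0>1$ and $\alpha<1$, depending only on $d$, such that $B(x+te,\alpha t)$ contains a removed ball of generation $k$ whenever $x\in\bR^d$ and $s_0\le2^kt\le2s_0$. Hence $W(x,e,\alpha)=\infty$. If $\nu\ne e$, then $B(\nu,\alpha')$ meets the lower half-space for $\alpha'$ close to $1$, and so $W(x,\nu,\alpha')=\infty$. By Theorem \ref{th:main}(d), $\cH^d(\cW\cap\bR^d)=0$, and then (b) and (c) give $\omega|_{\bR^d}\perp\cH^d$. Since $\omega|_{\bR^d}$ is dominated by the harmonic measure of the half-space, $\omega(\bR^d)=0$.

For $\ve_k=k^{-a}/10$ with $a>1/d$, the domain is therefore uniform, with rectifiable boundary of locally finite measure, and $\cH^d|_{\partial\Omega}\ll\omega$ holds exactly when $a>1/(d-1)$.

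\begin{thebibliography}{99}

\bibitem{Ai} H. Aikawa, \emph{On the minimal thinness in a Lipschitz domain}, Analysis \textbf{5} (1985), 347--382.

\bibitem{AAM} M. Akman, J. Azzam and M. Mourgoglou, \emph{Absolute continuity of harmonic measure for domains with lower regular boundaries}, Adv. Math. \textbf{345} (2019); arXiv:1605.07291.

\bibitem{ABaHM} M. Akman, M. Badger, S. Hofmann and J. M. Martell, \emph{Rectifiability and elliptic measures on 1-sided NTA domains with Ahlfors-David regular boundaries}, Trans. Amer. Math. Soc. \textbf{369} (2017), 5711--5745.

\bibitem{ABoHM} M. Akman, S. Bortz, S. Hofmann and J. M. Martell, \emph{Rectifiability, interior approximation and harmonic measure}, Ark. Mat. \textbf{57} (2019); arXiv:1601.08251.

\bibitem{AG} D. H. Armitage and S. J. Gardiner, \emph{Classical potential theory}, Springer, 2001.

\bibitem{AHM3TV} J. Azzam, S. Hofmann, J. M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa and A. Volberg, \emph{Rectifiability of harmonic measure}, Geom. Funct. Anal. \textbf{26} (2016), 703--728.

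\bibitem{AMTV} J. Azzam, M. Mourgoglou, X. Tolsa and A. Volberg, \emph{On a two-phase problem for harmonic measure in general domains}, Amer. J. Math. \textbf{141} (2019); arXiv:1609.06133.

\bibitem{Ba} M. Badger, \emph{Null sets of harmonic measure on NTA domains: Lipschitz approximation revisited}, Math. Z. \textbf{270} (2012), 241--262.

\bibitem{Bi} C. J. Bishop, \emph{A characterization of Poissonian domains}, Ark. Mat. \textbf{29} (1991), 1--24.

\bibitem{BJ} C. J. Bishop and P. W. Jones, \emph{Harmonic measure and arclength}, Ann. of Math. \textbf{132} (1990), 511--547.

\bibitem{Da} B. E. J. Dahlberg, \emph{Estimates of harmonic measure}, Arch. Rational Mech. Anal. \textbf{65} (1977), 275--288.

\bibitem{DJ} G. David and D. Jerison, \emph{Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals}, Indiana Univ. Math. J. \textbf{39} (1990), 831--845.

\bibitem{GG} S. J. Gardiner and M. Ghergu, \emph{Champagne subregions of the unit ball with unavoidable bubbles}, Ann. Acad. Sci. Fenn. Math. \textbf{35} (2010), 321--329.

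\bibitem{Ha} T. Hall, \emph{Sur la mesure harmonique de certains ensembles}, Ark. Mat. Astr. Fys. \textbf{25A} (1937), no. 28.

\bibitem{JK} D. Jerison and C. Kenig, \emph{Boundary behavior of harmonic functions in non-tangentially accessible domains}, Adv. Math. \textbf{46} (1982), 80--147.

\bibitem{LF} J. Lelong-Ferrand, \emph{\'Etude au voisinage de la fronti\`ere des fonctions surharmoniques positives dans un demi-espace}, Ann. Sci. \'Ecole Norm. Sup. \textbf{66} (1949), 125--159.

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Mc} J. E. McMillan, \emph{Boundary behavior of a conformal mapping}, Acta Math. \textbf{123} (1969), 43--67.

\bibitem{Mo1} M. Mourgoglou, \emph{Uniform domains with rectifiable boundaries and harmonic measure}, arXiv:1505.06167.

\bibitem{Mo2} M. Mourgoglou, \emph{Approximate tangents, harmonic measure, and domains with rectifiable boundaries}, arXiv:1602.00677.

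\bibitem{Po} Ch. Pommerenke, \emph{On conformal mapping and linear measure}, J. Analyse Math. \textbf{46} (1986), 231--238.

\bibitem{PS} S. C. Port and C. J. Stone, \emph{Brownian motion and classical potential theory}, Academic Press, 1978.

\bibitem{RR} F. and M. Riesz, \emph{\"Uber die Randwerte einer analytischen Funktion}, Quatri\`eme Congr\`es des Math\'ematiciens Scandinaves, Stockholm, 1916, 27--44.

\bibitem{To} X. Tolsa, \emph{Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions}, arXiv:2607.16457.

\bibitem{Wo1} T. H. Wolff, \emph{Plane harmonic measures live on sets of $\sigma$-finite length}, Ark. Mat. \textbf{31} (1993), 137--172.

\bibitem{Wo2} T. H. Wolff, \emph{Counterexamples with harmonic gradients in $\bR^3$}, Essays on Fourier analysis in honor of Elias M. Stein, Princeton University Press, 1995, 321--384.

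\bibitem{Wu} J.-M. Wu, \emph{On singularity of harmonic measure in space}, Pacific J. Math. \textbf{121} (1986), 485--496.

\bibitem{Z} W. P. Ziemer, \emph{Some remarks on harmonic measure in space}, Pacific J. Math. \textbf{55} (1974), 629--637.

\end{thebibliography}

\end{document}
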